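\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Span}{span}
\def\ddim{\mathbf{dim}\,}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathcal T}
\def\F{\mathcal F}
\def\bT{\overline{\mathcal T}}
\def\bF{\overline{\mathcal F}}
\def\U{\mathbf U}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}

\title[Multiplicative properties of dual canonical bases]{Generic extensions and multiplicative properties of dual canonical bases}
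\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the tensor product of two arbitrary simple modules over a simply-laced quantum loop algebra, neither of which is assumed to be real. If the product is simple, then extensions between the associated representations of a quiver with potential vanish generally. Conversely, if these extensions vanish on a product of dense open sets, then the product is simple. This proves the conjecture of Geiss and Schr\"oer on products of dual canonical basis vectors in all simply-laced Dynkin types. In the absence of isotropic summands, simplicity is equivalent to general vanishing, and Kac's canonical decomposition gives the unique factorization of a simple module into prime modules.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the questions at the origin of cluster algebras is to decide when the product of two vectors of the dual canonical basis $\mathbf B^*$ belongs to $\mathbf B^*$ \cite{BZ}. It is a special case of the problem of deciding when a tensor product of two simple modules over a quantum loop algebra is simple. In type $\mathbb A$, it is equivalent to the irreducibility problem for parabolic induction in $p$-adic general linear groups. Cluster algebras account for the products of cluster monomials \cite{KKKO}, but these exhaust the basis only in finite cluster type.

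Generic bases are much better behaved. The generic variables of Dupont \cite{Dupont} and the dual semicanonical basis vectors \cite{GLS05,GLS12} multiply as soon as $\Ext^1$ vanishes generally, and so they factor along Kac's canonical decomposition. The same rule cannot hold for $\mathbf B^*$. For the Kronecker quiver, the square of the variable $z$ attached to the isotropic root is a generic variable, whereas it is the sum $S_2(z)+1$ of two vectors of the Caldero--Zelevinsky basis \cite{Dupont}. Leclerc found the same phenomenon in type $\mathbb A_5$ \cite{Leclerc}. Geiss and Schr\"oer then amended a conjecture of Marsh and Reineke as follows: general vanishing of $\Ext^1$ should be necessary for multiplicativity, and vanishing on a \emph{product} of two dense open sets should be sufficient (see \cite[\S5]{GS} and \cite[\S3]{LM}). In this article we prove both assertions.

Let $Q$ be a Dynkin quiver with Coxeter number $h$, and let $\U$ be the corresponding quantum loop algebra over $\C$, where $q$ is not a root of unity. Colour the vertices of $Q$ by $\Z/2$ so that adjacent vertices have different colours. Let $\widehat I$ be the set of pairs $(i,r)\in Q_0\times\Z$ such that $i$ has colour $r$ modulo $2$. We denote by $\Lambda$ the path algebra of the quiver with vertex set $\widehat I$ and arrows $(i,r)\to(j,r+1)$, for $i$ and $j$ adjacent, modulo the mesh relations. Let $P_{i,r}$ be its indecomposable projective modules, and let $\tau$ be the translation given by $(\tau X)_{i,r}=X_{i,r-2}$.

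A \emph{dominant monomial} is a finite product $m=\prod Y_{i,r}^{w_{i,r}}$ with $(i,r+1)\in\widehat I$ and $w_{i,r}\geq0$. It determines a finite dimensional simple $\U$-module $L(m)$, and the study of arbitrary simple modules reduces to these \cite{HL10}. We set
$$P_m=\bigoplus P_{i,r+1}^{w_{i,r}},\qquad \Xi_m=\Hom_\Lambda(P_m,\tau P_m).$$
For $\xi\in\Xi_m$ and $\xi'\in\Xi_{m'}$, let $E(\xi,\xi')$ be the cokernel of
$$\Hom_\Lambda(P_m,P_{m'})\longrightarrow\Hom_\Lambda(P_m,\tau P_{m'}),\qquad s\longmapsto \xi's-\tau(s)\xi .$$
We write $\xi\perp\xi'$ if $E(\xi,\xi')=0=E(\xi',\xi)$, and $m\perp m'$ if this holds for some pair $(\xi,\xi')$.

For general $\xi$, the decomposition of $(P_m,\xi)$ into indecomposable pairs gives a factorization $m=m_1\cdots m_s$, called the \emph{canonical decomposition} of $m$. A summand $m_i$ is \emph{rigid} if $\xi\perp\xi$ for some $\xi\in\Xi_{m_i}$. It is \emph{isotropic} if $m_i\perp m_i$ but $m_i$ is not rigid. The remaining summands are the analogues of the non-isotropic imaginary Schur roots.

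\begin{theorem}\label{thm:main}
Let $m$ and $m'$ be dominant monomials.
\begin{enumerate}
\item If $L(m)\otimes L(m')$ is simple, then $m\perp m'$.
\item If there are dense open subsets $O\subset\Xi_m$ and $O'\subset\Xi_{m'}$ such that $\xi\perp\xi'$ for all $(\xi,\xi')\in O\times O'$, then $L(m)\otimes L(m')$ is simple.
\item If neither $m$ nor $m'$ has an isotropic summand, then $L(m)\otimes L(m')$ is simple if and only if $m\perp m'$.
\end{enumerate}
\end{theorem}

We deduce a unique prime factorization theorem in Corollary \ref{cor:prime}, and the conjecture of Geiss and Schr\"oer in Theorem \ref{thm:GS}. We do not prove the converse of (2); see Section \ref{sec:conj}.

The closest earlier results concern real or rigid objects. In type $\mathbb A$, Lapid and M\'inguez treated the regular rigid components and, more recently, the multiplicity free ones \cite{LM,LM26}. Droschl has just proved, by means of vanishing cycles, that every rigid component in type $\mathbb A$ gives a real module \cite{Droschl}. Sakamoto compared Newton polytopes of simple and generic characters in acyclic cluster type in order to classify the real modules there \cite{Sakamoto}. The main point of Theorem \ref{thm:main} is that both factors may be imaginary. The theory of heads and socles of \cite{KKKO} is then unavailable, and an invertible $R$-matrix no longer implies simplicity.

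Sections \ref{sec:generic} and \ref{sec:orth} deal with Jacobian algebras. We show that a generic variable is determined by any vertex of its Newton polytope, which is the analogue of the valuative independence of theta functions \cite{CMMM}. We then study the faces of the polytopes of two orthogonal presentations. The language of these sections comes from \cite{DF,Fei,BKT,AI}. In Section \ref{sec:simple} we transfer this information to simple $\U$-modules through vanishing cycles on quiver varieties, in the spirit of \cite{Na11,VV,Droschl}. Theorem \ref{thm:main} is proved in Section \ref{sec:mult}, by showing that every submodule of the tensor product reaches a well chosen face, and then a vertex of this face.

\section{Generic presentations}\label{sec:generic}

Let $J$ be a finite dimensional Jacobian algebra over $\C$ with vertex set $I$, and let $\Gamma$ be the complete Ginzburg dg algebra. Modules are finite dimensional, and $D=\Hom_\C(-,\C)$. The $J$-modules are perfect over $\Gamma$, and in the derived category of $\Gamma$ they satisfy functorially
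$$\Hom(X,X'[1])=\Ext^1_J(X,X'),\qquad \Hom(X,X'[i])=D\Hom(X',X[3-i]),$$
see \cite{Keller,KY}. A perfect object $K$ has a class $[K]\in\Z^I$, and
$$\chi(K,X):=\sum_i(-1)^i\dim\Hom(K,X[i])=[K]\cdot\ddim X .$$
The class of a module $X$ is $\beta\,\ddim X$, where $\beta$ is the skew-symmetric matrix such that $\beta e_v=\sum_{u\to v}e_u-\sum_{v\to u}e_u$.

A \emph{presentation} is a morphism $f:P_1\to P_0$ of projective $J$-modules. Its \emph{class} is $g=[P_0]-[P_1]\in\Z^I$, computed in the basis of indecomposable projectives. We set $M=\Coker f$ and $N=\Ker\nu f$, where $\nu$ is the Nakayama functor. We let $K$ be the cone of the lift of $f$ to $\operatorname{add}\Gamma$, so that $[K]=g$. The objects attached to a second presentation $f'$ are denoted by $g',M',N',K'$. For any module $X$ we have
\begin{equation}\label{eq:basic}
\begin{gathered}
\Hom(K,X)=\Hom(M,X),\qquad \Hom(K,X[1])=D\Hom(X,N),\\
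\Ext^1(M,X)\hookrightarrow\Hom(K,X[1]),\qquad \Ext^1(X,N)\hookrightarrow D\Hom(M,X),
\end{gathered}
\end{equation}
and $\Hom(K,X[i])=0$ for $i\neq0,1$. A \emph{general} presentation of class $g$ is a point of a suitable dense open subset of $\Hom(P_1,P_0)$. Up to contractible summands, the choice of $P_1$ and $P_0$ is immaterial \cite{DF}.

For a submodule $U\subset M$, define $K_U$ by the triangle $K_U\to K\to M/U\to K_U[1]$. Its class is $g-\beta\,\ddim M/U$. If $U_1\subset U_2$, there is a triangle $K_{U_1}\to K_{U_2}\to U_2/U_1\to K_{U_1}[1]$.

\begin{lemma}\label{lem:KU}
Functorially in the module $X$, we have
$$\Hom(K_U,X)=\Hom(U,X),\qquad\Hom(K_U,X[2])=D\Hom(X,M/U),$$
and $\Hom(K_U,X[i])=0$ for $i\neq0,1,2$.
\end{lemma}
\begin{proof}
The object $K_U$ lies in non-positive degrees and $H^0(K_U)=U$, which settles the case $i\leq0$. For $i\geq2$, the triangle gives $\Hom(K_U,X[i])=\Hom(M/U,X[i+1])$.
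\end{proof}

Let $\theta\in\R^I$, and write $\theta(X)=\theta\cdot\ddim X$. Let $\T_\theta$ (resp.\ $\bT_\theta$) consist of the modules whose non-zero quotients all have $\theta>0$ (resp.\ $\theta\geq0$). Let $\F_\theta$ (resp.\ $\bF_\theta$) consist of those whose non-zero submodules all have $\theta<0$ (resp.\ $\theta\leq0$). We recall some facts from \cite[\S3]{BKT}. The pairs $(\T_\theta,\bF_\theta)$ and $(\bT_\theta,\F_\theta)$ are torsion pairs; we denote the torsion submodules by $t_\theta X\subset\bar t_\theta X$. The \emph{semistable} modules form the abelian category $\bT_\theta\cap\bF_\theta$, whose simple objects are the \emph{stable} modules. The module $w_\theta X=\bar t_\theta X/t_\theta X$ is semistable, and
\begin{equation}\label{eq:w}
\Hom(X,X')=\Hom(w_\theta X,w_\theta X')\qquad(X\in\bT_\theta,\ X'\in\bF_\theta).
\end{equation}
We call a submodule $U\subset X$ \emph{$\theta$-extremal} if $\theta(X/U)$ is minimal. This holds if and only if $t_\theta X\subset U\subset\bar t_\theta X$ and $U/t_\theta X$ is semistable.

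For a general presentation of class $g$, we set
$$K^+=K_{\bar t_\theta M},\qquad K^-=K_{t_\theta M},\qquad g_\theta^\pm=[K^\pm].$$
We let $\Delta(g)$ be the convex hull of the dimension vectors of the quotients of $M$. A vertex of $\Delta(g)$ is the dimension vector of exactly one quotient.

Over a dense open subset of $H=\Hom(P_1,P_0)$, the modules $t_\theta M\subset\bar t_\theta M\subset M$ form vector bundles. At a point $f$ of this subset, a tangent vector $\eta\in H$ thus defines a self-extension $\omega(\eta)$ of $w=w_\theta M$. Let $s:K^+\to w$ be the canonical morphism.

\begin{lemma}\label{lem:versal}
The map $H\to\Hom(K^+,w[1])$, $\eta\mapsto\omega(\eta)s$, is surjective.
\end{lemma}
\begin{proof}
Put $U=\bar t_\theta M$ and $V=M/U$. Consider the canonical morphisms $\iota:U\to M$, $\pi:K\to M$, $\pi':K^+\to U$ and $j:K^+\to K$, so that $\pi j=\iota\pi'$. The vector $\eta$ defines self-extensions $\mu$ of $M$ and $\upsilon$ of $U$, with $\mu\iota=\iota\upsilon$. Up to sign, $\mu\pi$ is the class of the composite $P_1\xrightarrow{\eta}P_0\to M$. Hence $\mu\pi$ runs over all of $\Hom(K,M[1])$.

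The map $\Hom(K,M[1])\to\Hom(K,V[1])$ is onto, and $\Ext^1(M,V)$ embeds in its target. So every element of $\Ext^1(M,V)$ is the push-out of some $\mu$, and therefore restricts to zero on $U$. By duality, the map $\Hom(V,U[2])\to\Hom(V,M[2])$ is zero.

Now let $\alpha\in\Hom(K^+,U[1])$. By the above, $\iota\alpha$ vanishes on $V[-1]$, so it factors through $j$. Thus $\iota\alpha=\mu\pi j=\iota\upsilon\pi'$ for some $\eta$. Since $\Hom(K^+,V)=\Hom(U,V)=0$, we get $\alpha=\upsilon\pi'$. Finally, the map $\Hom(K^+,U[1])\to\Hom(K^+,w[1])$ sends $\upsilon\pi'$ to $\omega(\eta)s$. It is onto because $\Hom(K^+,t_\theta M[2])=D\Hom(t_\theta M,V)=0$.
\end{proof}

\begin{corol}\label{cor:petri}
Let $S$ be a stable module with $g_\theta^+\cdot\ddim S\leq0$. Then $\Hom(w_\theta M,S)=0$ for general $f$ of class $g$.
\end{corol}
\begin{proof}
Otherwise these spaces form a non-zero vector bundle over a dense open subset of $H$. A non-zero $p:w\to S$ then extends to first order in every direction, so that $p\,\omega(\eta)=0$ for all $\eta$. As $p$ is onto with semistable kernel, Lemma \ref{lem:KU} shows that $\Hom(K^+,w[1])\to\Hom(K^+,S[1])$ is onto. Lemma \ref{lem:versal} gives $\Hom(K^+,S[1])=0$. Hence $\chi(K^+,S)=\dim\Hom(w,S)>0$, a contradiction.
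\end{proof}

The next proof adapts the use of Chern classes to detect subrepresentations in \cite{CB}.

\begin{theorem}\label{thm:inj}
For every $\theta$, the maps $g\mapsto g_\theta^+$ and $g\mapsto g_\theta^-$ are injective.
\end{theorem}
\begin{proof}
Let $f$ and $f'$ be general. It suffices to prove, for all $\theta$, that $g_\theta^-=g'^-_\theta$ implies $g_\theta^+=g'^+_\theta$. Indeed, along the ray $\theta+t(1,\dots,1)$, $t\geq 0$, the classes change at finitely many values of $t$, where they jump from $g^-$ to $g^+$, and for large $t$ they are equal to $g$ and $g'$.

Assume therefore that $g_\theta^-=g'^-_\theta$. Put $w=w_\theta M$ and $d=\ddim w$. By symmetry, it is enough to show that $w_\theta M'$ has a submodule of dimension $d$. Let $\mathcal Y$ be the closure, in the variety of modules of dimension $d$, of the set of modules isomorphic to $w_\theta M$ for some general $f$. It is irreducible. As $\Hom(K^+,w)=\End(w)$, Lemma \ref{lem:versal} gives
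\begin{equation}\label{eq:dimY}
\begin{aligned}
\dim\mathcal Y&\geq\dim GL(d)-\dim\End(w)+\dim\Hom(K^+,w[1])\\
&=\dim GL(d)-g_\theta^+\cdot d=\dim GL(d)-g_\theta^-\cdot d .
\end{aligned}
\end{equation}

By Lemma \ref{lem:KU}, $J\otimes^L_\Gamma K^-$ is represented by a complex of projective modules in degrees $-2,-1,0$. Applying $\nu$, we obtain a complex $I^0\xrightarrow{\partial}I^1\to I^2$ of injective modules such that
$$\Ker\partial=M/t_\theta M,\qquad \Coker\big(\Hom(X,I^1)\to\Hom(X,I^2)\big)=D\Hom(t_\theta M,X).$$
Moreover $[I^0]-[I^1]+[I^2]=g_\theta^-$ in the basis of indecomposable injectives. There is a similar complex for $f'$. After adding contractible summands, we may assume that it has the same term $I^0$.

Consider the pairs $(X,\sigma)$ such that $X\in\mathcal Y$ is semistable, $\sigma\in\Hom(X,I^0)$, and $\Ker\sigma$ contains no non-zero semistable submodule. Replace $\theta$ by an integral vector with the same signs on all dimension vectors $\leq d$. These pairs are then stable modules of dimension $(d,1)$ over the one-point coextension of $J$ by $I^0$, for the weight
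$$(e,\epsilon)\longmapsto c\,\theta\cdot e+|e|-\epsilon|d|\qquad(c\gg0).$$
This weight has no strictly semistable modules of dimension $(d,1)$. By \cite{King}, the quotient $\mathcal H$ of the set of pairs by the free action of $GL(d)$ is a projective variety, with tautological bundles $\mathcal X_v$. It is irreducible, of dimension $\dim\mathcal Y+[I^0]\cdot d-\dim GL(d)$.

The kernels of the surjections $\Hom(X,I^1)\to\Hom(X,I^2)$ form a vector bundle $\mathcal B$ on $\mathcal H$, whose class is $\sum_v([I^0]-g_\theta^-)_v[\mathcal X_v^\vee]$. By \eqref{eq:dimY}, its rank is at most $\dim\mathcal H$. The section $\partial\sigma$ vanishes if and only if $\sigma$ lands in $M/t_\theta M$, hence in $w$. In this case $\Ker\sigma$ is semistable, so $\sigma$ is injective. The section therefore vanishes at exactly one point. It follows that the rank of $\mathcal B$ equals $\dim\mathcal H$, and that its top Chern class has positive degree \cite[\S14.1]{Fulton}.

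The bundle attached to $f'$ has the same class in $K^0(\mathcal H)$, so its section also has a zero. This zero is an embedding of a module of dimension $d$ into $w_\theta M'$.
\end{proof}

From now on we assume that the potential is non-degenerate and that the quiver has a green-to-red sequence.

\begin{corol}\label{cor:homog}
We have $\Delta(kg)=k\Delta(g)$ for all $k\geq1$.
\end{corol}
\begin{proof}
The upper cluster algebra with principal coefficients has a basis of generic variables \cite{Qin} and a basis of theta functions \cite{GHKK}. Both are pointed, so two elements with the same $g$-vector occur with coefficient $1$ in the expansion of one another. The Newton polytope of the generic variable of class $g$ is an affine copy of $\Delta(g)$.

By Theorem \ref{thm:inj}, distinct generic variables have distinct leading monomials with respect to a general linear form. So the Newton polytope of a linear combination of generic variables contains the polytope of each of its terms. The same holds for theta functions, by the valuative independence theorem of \cite{CMMM}. Hence the two bases have the same Newton polytopes. The reciprocity theorem $\operatorname{val}_v(\vartheta_u)=\operatorname{val}_u(\vartheta_v)$ of \cite{CMMM} shows that the support function of the polytope of $\vartheta_u$ is positively homogeneous in $u$.
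\end{proof}

\section{Orthogonal presentations}\label{sec:orth}

We write $f\perp f'$ if $\Hom(M,N')=0=\Hom(M',N)$. We write $g\perp g'$ if this holds for some pair of presentations of these classes, and hence for a general pair. The \emph{summands} of $g$ are the classes of the indecomposable non-contractible summands of a general presentation. If $g\perp g'$, then a general presentation of class $g+g'$ is a direct sum of general presentations of classes $g$ and $g'$ \cite[Theorem 4.4]{DF}.

Consider the rational polyhedral cone
$$C(f)=\{\theta\in\R^I\mid M\in\bT_\theta,\ N\in\bF_\theta\}.$$
We denote it by $C(g)$ when $f$ is general. By \eqref{eq:basic}, $f\perp f'$ implies $g\in C(f')$. Corollary \ref{cor:homog}, applied to $J$ and to $J^{\rm op}$, gives $C(kg)=C(g)$.

\begin{lemma}\label{lem:orth}
Assume that $f\perp f'$, and let $\theta$ lie in the relative interior of $C(f')$. Let $U\subset M$ be $\theta$-extremal. Then $[K_U]\in\Span C(f')$, and $\RHom(K_U,V')=0$ for every quotient $V'$ of $M'$ with $\theta(V')=0$.
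\end{lemma}
\begin{proof}
Let $V'$ run over the quotients of $M'$, and $U'$ over the submodules of $N'$, on which $\theta$ vanishes. These modules are semistable. Their dimension vectors give the inequalities defining $C(f')$ which are tight at $\theta$, so they are orthogonal to $C(f')$, and in particular to $g$. Since $\Hom(K,V'[1])=0$, we obtain $\RHom(K,V')=0$.

Let $\mathcal S$ be the set of stable factors of $w_\theta M'\oplus w_\theta N'$, and put $V=M/U$. Assume first that $w_\theta V=\bar t_\theta M/U$ has no factor in $\mathcal S$. By \eqref{eq:w}, there is no non-zero morphism to $V$ from any of $V'$, $U'$, $M'$ and $\Ker(M'\to V')$. In particular
$$\Hom(K_U,V'[2])=0=\Hom(K_U,U'[2]).$$
Moreover, there are embeddings
\begin{gather*}
\Ext^1(V',V)\hookrightarrow\Ext^1(M',V)\hookrightarrow D\Hom(V,N')=0,\\
\Hom(U,N')\hookrightarrow\Ext^1(V,N')\hookrightarrow D\Hom(M',V)=0 .
\end{gather*}
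The first line gives $\Hom(K_U,V'[1])=\Hom(V,V'[2])=0$. The second gives $\Hom(K_U,U')=0$. Thus $\RHom(K_U,V')$ is concentrated in degree $0$, and $\RHom(K_U,U')$ in degree $1$.

It follows that $\theta+\epsilon[K_U]\in C(f')$ for small $\epsilon>0$, so $[K_U]\in\Span C(f')$. The Euler characteristics of the two complexes are then zero, and so both complexes vanish. Consequently $\RHom(K_U,S)=0$ for every $S\in\mathcal S$, and $U$ has no quotient in $\mathcal S$.

Our assumption holds for $U=\bar t_\theta M$. The last assertion shows that it propagates down any Jordan--H\"older filtration of $w_\theta M$. It therefore holds for every $\theta$-extremal $U$.
\end{proof}

\begin{prop}\label{prop:sat}
For $g,g'\in\Z^I$, we have $g\perp g'$ if and only if $g\in C(g')$.
\end{prop}
\begin{proof}
Let $g\in C(g')$, and fix a general $f'$ of class $g'$. We use \cite[Theorem 3.6]{Fei} in the following form: if $X\in\bT_g$ and $X'\in\bF_g$, then for some $k\geq1$ a general presentation of class $kg$ satisfies $\Hom(K,X[1])=0=\Hom(K,X')$. This gives $kg\perp g'$, whence $g'\in C(kg)=C(g)$. The hypothesis is thus symmetric, and it suffices to prove that $\Hom(M,N')=0$ for general $f$ of class $g$.

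Take $\theta$ in the relative interior of $C(g')$. By Corollary \ref{cor:homog} and Lemma \ref{lem:orth}, the vector $kg_\theta^+=(kg)_\theta^+$ lies in $\Span C(g')$. It is therefore orthogonal to the stable factors of $w_\theta N'$. Corollary \ref{cor:petri} and \eqref{eq:w} give $\Hom(\bar t_\theta M,N')=0$. For $V=M/\bar t_\theta M$, we have $\Hom(M',V)=0$ and $g'\cdot\ddim V\geq0$. So $\Hom(V,N')=0$ by \eqref{eq:basic}.
\end{proof}

For the rest of this section, fix classes $g\perp g'$. Put $\fa=C(g')$. Let $f_\fa$ be a direct sum of general presentations whose classes generate the cone $\fa$, and put $\fb=C(f_\fa)$. By Proposition \ref{prop:sat}, we have $g\in\fa$, $g'\in\fb$, and $a\perp b$ for all lattice points $a\in\fa$ and $b\in\fb$. A summand of a lattice point of $\fa$ lies in $\fa$, and the same holds for $\fb$.

Choose $\theta_\fa$ and $\theta_\fb$ in the relative interiors of $\fa$ and $\fb$, and put
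\begin{equation}\label{eq:theta}
\theta=\theta_\fa+\theta_\fb .
\end{equation}
We make this choice so that every integral vector orthogonal to $\theta$ is orthogonal to $\fa+\fb$.

\begin{lemma}\label{lem:additive}
A submodule of any module $X$ is $\theta$-extremal if and only if it is both $\theta_\fa$-extremal and $\theta_\fb$-extremal.
\end{lemma}
\begin{proof}
Let $a\in\fa$ and $b\in\fb$ be lattice points. The general cokernel of class $a$ lies in $\bT_b$, and it has a non-zero morphism to every non-zero module in $\T_a$. Hence $\T_a\subset\bT_b$, and likewise $\T_b\subset\bT_a$ (compare \cite{AI}). So $t_aX+t_bX$ is both $a$-extremal and $b$-extremal. The minimum of $a+b$ on the quotients of $X$ is thus the sum of the minima of $a$ and of $b$. By homogeneity and continuity, this remains true for real $a\in\fa$ and $b\in\fb$.
\end{proof}

Let $f$ and $f'$ be general, and let $U\subset M$ and $U'\subset M'$ be $\theta$-extremal. Lemma \ref{lem:orth}, applied to the pairs $(f,f')$ and $(f',f_\fa)$, gives
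\begin{equation}\label{eq:spans}
[K_U]\in\Span\fa,\qquad[K'_{U'}]\in\Span\fb .
\end{equation}
In the next proof, stability refers to $\theta$, and we write $w(f)=w_\theta M$.

\begin{prop}\label{prop:indep}
Assume that $f\perp f'$ for all $(f,f')$ in a product $O\times O'$ of dense open sets. Suppose that, for general $f$ and $f'$, both $w(f)$ and $w(f')$ have a semistable quotient of dimension vector $k$. Then $k=0$.
\end{prop}
\begin{proof}
We shrink $O$ and $O'$ so that they consist of general presentations.

\emph{Step 1.} Let $X$ be semistable, with no stable factor in common with $w(f)$. For extremal $U$, we have $\Hom(U,X)=0=\Hom(X,M/U)$ by \eqref{eq:w}. We also have $\chi(K_U,X)=0$, by \eqref{eq:spans} and the choice of $\theta$. Lemma \ref{lem:KU} gives
\begin{equation}\label{eq:foreign}
\RHom(K_U,X)=0,\quad\text{hence}\quad\RHom(S,X)=0
\end{equation}
for every stable factor $S$ of $w(f)$. The same holds for $f'$.

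\emph{Step 2. A fixed stable module is not a factor of $w(f)$ for general $f$.} Let $\mathcal S$ be the finite set of stable modules which are factors of $w(f)$ for general $f$, and choose $f_0\in O$ for which all of them occur. For general $f$, the factors of $w(f)$ outside $\mathcal S$ are not factors of $w(f_0)$. By \eqref{eq:foreign} and duality, they have no extensions with $\mathcal S$ in either direction. So the factors in $\mathcal S$ form a direct summand of $w(f)$. This summand is zero by Corollary \ref{cor:petri}. The same holds for $f'$.

\emph{Step 3.} Let $(f,f')\in O\times O'$, and let $U\subset M$ and $U'\subset M'$ be extremal. Lemmas \ref{lem:additive} and \ref{lem:orth}, the latter applied to $\theta_\fa$, give $\RHom(K_U,M'/U')=0$. Therefore
\begin{equation}\label{eq:uniform}
\RHom(S,S')=0=\RHom(S',S)
\end{equation}
for all stable factors $S$ of $w(f)$ and $S'$ of $w(f')$.

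\emph{Step 4.} By Step 2, there are $f_1,f_2\in O$ such that $w(f_1)$ and $w(f_2)$ have no common factor. Take a smooth projective curve $P$, finite over the line through $f_1$ and $f_2$, over whose function field the stable factors of $w(f)$ are defined. As the framed moduli spaces used above are projective, these factors extend to families of semistable modules over $P$. Having a given stable factor is a closed condition on semistable modules, so none of these families is constant.

Among the families which sweep out the same curve in the moduli space of semistable modules, keep only one. Call the resulting families $\mathcal E_1,\dots,\mathcal E_s$. Let $f$ correspond to a general point of $P$, and put $w=w(f)$. Each stable factor of $w$ is a fibre of exactly one $\mathcal E_l$, and is not a factor of any fibre of the other families. We call $l$ its \emph{type}.

For a perfect object $G$, the complex $\RHom(G,\mathcal E_j)$ is a bounded complex of vector bundles on $P$. Put
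$$\delta_j(G)=-\deg\RHom(G,\mathcal E_j)=-\sum_v[G]_v\deg(\mathcal E_j)_v .$$
Suppose that this complex is generically acyclic, and that the cohomology of its fibres lies in degrees $i$ and $i+1$. Then its only cohomology sheaf is a torsion sheaf in degree $i+1$. Hence $(-1)^i\delta_j(G)\geq0$, with equality only if all fibres are acyclic. By \eqref{eq:foreign}, this applies to $K^+$ with $i=0$, to $K^-$ with $i=1$, and to a factor of type $l\neq j$ with $i=1$. Let $c_{jl}$ be the value of $\delta_j$ on a factor of type $l$. We obtain:
\begin{itemize}
\item[(a)] $\delta_j(w)=\delta_j(K^+)-\delta_j(K^-)\geq0$, and the inequality is strict if $w$ has a stable quotient of type $j$;
\item[(b)] $c_{jl}\leq0$ for $l\neq j$, and if $c_{jl}=0$ there are no extensions between factors of types $j$ and $l$.
\end{itemize}

\emph{Step 5.} All but finitely many fibres of the $\mathcal E_j$ are factors of some $w(f_3)$ with $f_3\in O$. By Step 2, we can choose $f'\in O'$ such that $w(f')$ has no factor in common with the remaining fibres. By \eqref{eq:uniform} and \eqref{eq:foreign}, every $\delta_j$ vanishes on the factors of $w(f')$. It therefore vanishes on every module of dimension $k$.

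Let $\mu_l>0$ be the number of factors of type $l$ in $w$, and let $\kappa_l$ be this number for a semistable quotient of $w$ of dimension $k$. Suppose that $k\neq0$. Put $t=\max_l\kappa_l/\mu_l>0$, and let $A$ be the set of types where the maximum is attained. For $j\in A$, we have
$$t\,\delta_j(w)=\sum_lc_{jl}(t\mu_l-\kappa_l)=\sum_{l\notin A}c_{jl}(t\mu_l-\kappa_l).$$
The left side is non-negative, and each term on the right is non-positive. So $\delta_j(w)=0$, and $c_{jl}=0$ for all $l\notin A$. By (b), the factors with types in $A$ form a non-zero direct summand of $w$. This summand has a stable quotient, which contradicts (a).
\end{proof}

\section{From generic presentations to simple modules}\label{sec:simple}

\subsection{The Jacobian algebra}
A $\Lambda$-module $X$ with a morphism $X\to\tau X$ is the same as a module over the Jacobian algebra $\widehat J$ of \cite{HL16}. This algebra is obtained by adding arrows $\varepsilon:(i,r)\to(i,r-2)$, the potential being the sum of the products of these arrows with the mesh relations. For $\xi\in\Xi_m$, the module $M_\xi=(P_m,\xi)$ is the cokernel of
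$$f_\xi=\varepsilon-\xi:\ \bigoplus(\widehat Je_{i,r-1})^{w_{i,r}}\longrightarrow\bigoplus(\widehat Je_{i,r+1})^{w_{i,r}} .$$
The class of $f_\xi$ is $g(m)=\sum w_{i,r}(e_{i,r+1}-e_{i,r-1})$. We extend $g$ to an injective homomorphism on all Laurent monomials. For $v=(i,r)\in\widehat I$, the usual monomial $A_v=Y_{i,r-1}Y_{i,r+1}\prod_{j\sim i}Y_{j,r}^{-1}$ satisfies $g(A_v)=\beta e_v$.

Let $N_\xi=\Ker\nu f_\xi$, and put
$$\bar m=\prod Y_{i,-r}^{w_{i,r}},\qquad m^*=\prod Y_{i^*,r-h}^{w_{i,r}},$$
where $i\mapsto i^*$ is the involution induced by the longest element of the Weyl group. The reflection $r\mapsto-r$ identifies $\widehat J$ with its opposite, and it turns the transpose of $f_\xi$ into a presentation of the same form for $\bar m$. In particular, $N_\xi$ is the injective $\Lambda$-module with socle $\bigoplus S_{i,r-1}^{w_{i,r}}$, and this module is $P_{m^*}$. We obtain linear isomorphisms $\Xi_m\simeq\Xi_{\bar m}$ and $\Xi_m\simeq\Xi_{m^*}$ such that
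\begin{equation}\label{eq:N}
DN_\xi\simeq M_{\bar\xi},\qquad N_\xi\simeq M_{\xi^*}.
\end{equation}

Each argument below involves finitely many monomials. We let $J$ be the quotient of $\widehat J$ by the vertices $(i,r)$ with $r$ outside a very large interval containing an even number of integers. It is the finite dimensional Jacobian algebra of a rigid, hence non-degenerate, potential. Its quiver is the triangle product of a Dynkin quiver with a quiver of type $\mathbb A$, and it has a green-to-red sequence (see \cite{HL16,Keller13}). So the previous sections apply to $J$.

By construction, $E(\xi,\xi')=\Hom(K_\xi,M_{\xi'}[1])$. In particular $\Xi_m$ surjects onto $E(\xi,\xi)$, which is the normal space to the orbit of $f_\xi$ under $\operatorname{Aut}P_0\times\operatorname{Aut}P_1$. The orbits meeting a dense open subset of $\Xi_m$ therefore form a dense open set of presentations. It follows that orthogonality, summands and the hypothesis of Theorem \ref{thm:main}(2) have the same meaning for $m$ and for $g(m)$.

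\subsection{Newton polytopes}
The $\ell$-weights of $L=L(m)$ have the form $mA^{-n}$, where $A^n=\prod A_v^{n_v}$ and $n\geq0$ \cite{FM}. Let $L_n$ be the corresponding $\ell$-weight space, and put $\supp L=\{n\mid L_n\neq0\}$. We denote by $\Quot_n(X)$ the variety of quotients of $X$ of dimension $n$.

We use Nakajima's graded quiver varieties $\pi:\mathfrak M_n\to\mathfrak M_0$ attached to $m$, in the transposed convention. A point of $\mathfrak M_n$ is an isomorphism class of triples $(B,\mathsf i,\mathsf j)$. Here $B$ is a representation of the quiver of $\Lambda$ on a space $V$ of dimension $n$, and
$$\mathsf i:\C^{w_{i,r}}\to V_{i,r+1},\qquad \mathsf j:V_{i,r-1}\to\C^{w_{i,r}}.$$
The moment map $\mu=\sum\pm BB+\mathsf{ij}$ is required to vanish, and the image of $\mathsf i$ to generate $V$. We recall the following results from \cite{Na01}, in particular Theorem 14.3.2 there.
\begin{itemize}
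\item The variety $\mathfrak M_n$ is smooth and $\pi$ is projective. The fibre $\pi^{-1}(0)=\{\mathsf j=0\}$ is the variety of quotients of dimension $n$ of the $\Lambda$-module $P_m$.
\item The complex $\pi_*\C_{\mathfrak M_n}$ is a sum of even shifts of intersection complexes, normalized to have generic stalk in degree $0$. They are indexed by the finitely many dominant monomials $m''=mA^{-c}$, $c\geq 0$. The total multiplicity of the complex indexed by $m''$ is the multiplicity of $mA^{-n}$ in $L(m'')$.
\item The complex indexed by $m$ is the skyscraper sheaf $\C_0$, and its multiplicity space is $L_n$. The Cartan loop generators $h_{i,k}$ act on it through tautological classes. These are obtained from the formula for their eigenvalues by replacing the $n_{i,s}$ copies of $q^s$ by the $q^se^x$, where $x$ runs over the Chern roots of the tautological bundle $\mathcal V_{i,s}$ (or of its dual, according to conventions).
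\end{itemize}

\begin{theorem}\label{thm:newton}
Let $L=L(m)$ and $\xi\in\Xi_m$.
\begin{enumerate}
\item A class in $H^*(\mathfrak M_n)$ which restricts to zero on $\Quot_n(M_\xi)$ acts by zero on $L_n$. In particular, $\Quot_n(M_\xi)\neq\emptyset$ for all $n\in\supp L$.
\item The convex hull of $\supp L$ is $\Delta(g(m))$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix a basis of $\Lambda$ consisting of paths. Then $\xi$ defines maps $\xi(B,\mathsf i):\C^{w_{i,r}}\to V_{i,r-1}$, and a function $\hat\xi=\operatorname{tr}(\mathsf j\,\xi(B,\mathsf i))$ on $\mathfrak M_0$. A point $(B,\mathsf i,0)$ is critical for $\hat\xi\pi$ if and only if $d\hat\xi=\operatorname{tr}(\varepsilon\,d\mu)$ for some Lagrange multiplier $\varepsilon:V\to\tau V$. This equation says that $\varepsilon$ commutes with $B$ and that $\varepsilon\mathsf i=\xi(B,\mathsf i)$. The critical locus thus meets $\pi^{-1}(0)$ in $\Quot_n(M_\xi)$.

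Let $\Phi$ be the stalk at $0$ of the vanishing cycle functor of $\hat\xi$, normalized by $\Phi(\C_0)=\C$. By proper base change, $\Phi(\pi_*\C_{\mathfrak M_n})$ is the cohomology of a complex supported on $\Quot_n(M_\xi)$. So $H^*(\mathfrak M_n)$ acts on it through restriction to this variety. The space $L_n$ is a direct summand of $\Phi(\pi_*\C_{\mathfrak M_n})$, and the action on $L_n$ is the corresponding diagonal block. This proves (1).

Now let $\xi$ be general, and put
$$X_m=\sum_n\chi\big(\Phi(\pi_*\C_{\mathfrak M_n})\big)\,mA^{-n}.$$
This is $\chi_q(L(m))$ plus a combination of $q$-characters with lower highest monomials. Its exponents $n$ lie in $\Delta(g(m))$.

The functions $\hat\xi$ define a map $\mathfrak M_0\to\Xi_m^\vee$, whose composite with $\pi$ has zero fibre $\pi^{-1}(0)$. Take a Whitney stratification adapted to this composite. A general covector $\xi$ at the origin is not a limit of conormal vectors to the other strata. Hence all critical points of $\hat\xi\pi$ near $\pi^{-1}(0)$ lie in $\pi^{-1}(0)$. If $n$ is a vertex of $\Delta(g(m))$, then $\Quot_n(M_\xi)$ is therefore a single isolated critical point. The coefficient of $mA^{-n}$ in $X_m$ is its Milnor number up to sign, so it is non-zero.

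Write $\chi_q(L(m))=\sum c_{m''}X_{m''}$, where $c_m=1$. Order the monomials $mA^{-n}$ by the value of $\theta\cdot n$, for a general $\theta$. The image under $g$ of the least monomial of $X_{m''}$ is $g(m'')_\theta^+$. By Theorem \ref{thm:inj}, these least monomials are pairwise distinct, so the least of them does not cancel. The minimum of $\theta$ on $\supp L$ is thus at most its minimum on $\Delta(g(m))$. Together with (1), this proves (2).
\end{proof}

One of the two duals of $L(m)$ is $L(m)^*=L(m^*)$, and its lowest monomial is $m^{-1}$ \cite{FM}. Applying the theorem to $m^*$ and using \eqref{eq:N}, we get the following.

\begin{corol}\label{cor:dual}
Let $\xi\in\Xi_m$ be general. The $\ell$-weights of $L(m)^*$ have the form $m^{-1}A^{c}$, where $c$ is the dimension vector of a submodule of $N_\xi$. Every vertex of the convex hull of these dimension vectors occurs.
\end{corol}

\subsection{$R$-matrices}
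Let $\U^\pm$ and $\U^0$ be the subalgebras generated by the Drinfeld generators $x^\pm_{i,k}$ and by the Cartan currents. We use the coproduct for which
\begin{equation}\label{eq:coprod}
x^+_{i,k}\mapsto x^+_{i,k}\otimes1+\cdots,\qquad x^-_{i,k}\mapsto1\otimes x^-_{i,k}+\cdots,\qquad h_{i,k}\mapsto h_{i,k}\otimes1+1\otimes h_{i,k}+\cdots .
\end{equation}
In the first and third formulas, the second factors of the omitted terms have strictly positive weight. In the second formula, their first factors have strictly negative weight \cite{Damiani}. The \emph{depth} of a vector in $L_n$ is $|n|$.

\begin{prop}\label{prop:R}
Let $L=L(m)$ and $L'=L(m')$.
\begin{enumerate}
\item If $L\otimes L'$ is simple, then $g(m')\cdot n\geq0$ for all $n\in\supp L$.
\item If $m\perp m'$, then $L\otimes L'\simeq L'\otimes L$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $g'=g(m')$, and let $v'$ be a highest vector of $L'$. Let $R(u):L_u\otimes L'\to L'\otimes L_u$ be the normalized $R$-matrix. It is rational in the spectral parameter $u$, and it preserves the product of the highest vectors. Let $R^0(u)\in\End L$ be its block from $L\otimes v'$ to $v'\otimes L$.

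By the triangular factorization of the universal $R$-matrix, $R^0(u)$ acts on $L_n$, up to a scalar, as the exponential of a linear combination of the $h_{i,k}$. Its eigenvalue on $L_n$ is a non-zero constant times
\begin{equation}\label{eq:R0}
\prod_{i,r,s}(1-uq^{s-r})^{g'_{i,r}\,n_{i,s}},
\end{equation}
see \cite{Damiani} and \cite[Proposition 5.8 and \S7]{FH}. This function has order $g'\cdot n$ at $u=1$.

If $R(u)$ has a pole at $1$, its leading coefficient is a non-zero morphism $\rho:L\otimes L'\to L'\otimes L$ which kills the product of the highest vectors. This is impossible if $L\otimes L'$ is simple, and (1) follows.

We claim that any non-zero morphism $\rho$ has a non-zero block from $L\otimes v'$ to $v'\otimes L$. Consider the least depth at which $\rho$ is non-zero. By \eqref{eq:coprod} and induction on the depth of the second factor, $L\otimes L'$ is spanned by $L\otimes v'$ and the images of the $x^-_{i,k}$. So $\rho(y\otimes v')\neq0$ for some $y$ of this depth, and this vector is killed by all $x^+_{i,k}$. By \eqref{eq:coprod} again, its component of least depth in the first factor is killed by all $x^+_{i,k}\otimes1$. As $L'$ is simple, this component lies in $v'\otimes L$. This proves the claim. Hence $R(u)$ is regular at $1$ as soon as $R^0(u)$ is.

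Let $\xi\perp\xi'$. On $L_n$, the operator $R^0(u)$ is given by the cohomology class obtained from \eqref{eq:R0} by inserting Chern roots. The factors with $s\neq r$ are invertible at $u=1$. The remaining factor is the multiplicative characteristic class $\prod(1-ue^x)$ of $\sum_vg'_v[\mathcal V_v]$, or of its dual.

For every quotient $V$ of $M_\xi$, the map $\Hom(f_{\xi'},V)$ is onto, because $E(\xi',\xi)=0$. So the restriction of $\sum_vg'_v[\mathcal V_v]$ to $\Quot_n(M_\xi)$ is the class of a vector bundle. The characteristic class thus restricts to a polynomial in $u$. By Theorem \ref{thm:newton}(1), $R^0(u)$ is regular at $1$, and so is $R(u)$. Exchanging $L$ and $L'$, we see that its inverse is regular as well.
\end{proof}

\subsection{Extremal vectors}
Let $\theta\in\R^I$. We call a point of the support of a module \emph{extremal} if $\theta$ attains its minimum there. Let $L=L(m)$, and put $d=\ddim M_\xi/\bar t_\theta M_\xi$ for general $\xi$. By Theorem \ref{thm:newton}, $d$ is an extremal point of $\supp L$. Every extremal point has the form $d+k$, where $k$ is the dimension vector of a semistable quotient of $w_\theta M_\xi$.

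\begin{lemma}\label{lem:extremal}
The space $L_d$ has dimension one. If $n$ is extremal and $0\neq y\in L_n$, then some vector in $\U^+y$ has a non-zero component in $L_d$.
\end{lemma}
\begin{proof}
The images in $\End L$ of the span of the $x^+_{i,k}$ and of the span of the $x^-_{i,k}$ are stable under brackets with the $h_{j,l}$. They are therefore spanned by operators which are homogeneous for the grading by $n$. These have degrees of the form $-e_v$ and $e_v$ respectively \cite{MY}.

As $L$ is simple, $L_d$ is spanned by vectors $u^0u^-u^+y$. Here $u^0\in\U^0$, and $u^-$ and $u^+$ are products of homogeneous operators, of total degrees $c\geq0$ and $d-n-c$. Let $c\neq0$. If $\theta\cdot c\geq0$, then $d-c\notin\supp L$, so $u^+y=0$. If $\theta\cdot c<0$, then $n+c\notin\supp L$, so $u^-y=0$. In this case $u^-u^+y=[u^-,u^+]y$, which is a combination of vectors of the same form with smaller $|c|$.

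By induction, $L_d$ is spanned by the vectors with $c=0$. This gives the second assertion. For $n=d$, it shows that $L_d$ is simple over the commutative algebra $\U^0$, which gives the first.
\end{proof}

Let $L'=L(m')$ and define $d'$ in the same way. We index the $\ell$-weights of $L\otimes L'$ and of its submodules by writing them as $mm'A^{-n}$.

\begin{lemma}\label{lem:singular}
Let $F\subset L\otimes L'$ be a submodule. Let $n$ be minimal among the extremal points of $\supp(L\otimes L')$ which lie in $\supp F$. Then $n-d\in\supp L'$.
\end{lemma}
\begin{proof}
Give $L\otimes L'$ the decreasing filtration by the depth of the first factor. By \eqref{eq:coprod}, the associated graded space of $F$ is stable under $\U^+\otimes1$. It is graded by the total $\ell$-weight, with the same multiplicities as $F$. Take a vector of degree $n$ in it, with a non-zero component in some $L_a\otimes L'_{n-a}$. Both $a$ and $n-a$ are extremal. By Lemma \ref{lem:extremal}, the extremal point $d+n-a$ lies in $\supp F$. Since $d\leq a$, the minimality of $n$ gives $a=d$.
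\end{proof}

\section{Multiplicative properties}\label{sec:mult}

We now prove Theorem \ref{thm:main}. Put $L=L(m)$, $L'=L(m')$, $g=g(m)$ and $g'=g(m')$.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
By Proposition \ref{prop:R}(1) and Theorem \ref{thm:newton}(2), we have $M_\xi\in\bT_{g'}$ for general $\xi$. Twisting by the Cartan involution and dualizing shows that $L(\bar m)\otimes L(\bar m')$ is also simple \cite{CP}. The class $g(\bar m')$ is the reflection of $-g'$. So the same argument and \eqref{eq:N} give $N_\xi\in\bF_{g'}$. Thus $g'\in C(g)$, and $g\perp g'$ by Proposition \ref{prop:sat}.
\end{proof}

From now on, assume that $g\perp g'$. Let $\fa$, $\fb$ and $\theta$ be as in \eqref{eq:theta}, and let $d$ and $d'$ be the least extremal points of $\supp L$ and $\supp L'$. Put $w=w_\theta M_\xi$ and $w'=w_\theta M_{\xi'}$ for general $\xi$ and $\xi'$.

\begin{prop}\label{prop:face}
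Let $F$ be a simple submodule of $L\otimes L'$. The least extremal point of $\supp F$ is $d+d'+k$, where $k$ is the dimension vector both of a semistable quotient of $w$ and of a semistable quotient of $w'$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:R}(2), $F$ embeds in both $L\otimes L'$ and $L'\otimes L$. By adjunction, $L$ is a quotient of the tensor product of $F$ and $L'^*$, taken in a suitable order. By Corollary \ref{cor:dual}, every $a\in\supp L$ is thus of the form $n-c$, where $n\in\supp F$ and $c$ is the dimension vector of a submodule of $N_{\xi'}$.

Since $\theta_\fa\in C(g')$, we have $\theta_\fa\cdot c\leq0$, so that $\theta_\fa\cdot n\leq\theta_\fa\cdot a$. Moreover the minimum of $\theta_\fa$ on $\supp L'$ is zero. Hence $\theta_\fa$ has the same minimum on $\supp F$ and on $\supp(L\otimes L')$. By symmetry, the same holds for $\theta_\fb\in C(g)$.

Now apply Theorem \ref{thm:newton}(2) and Lemma \ref{lem:additive} to the simple module $F$. They show that an extremal point of $\supp F$ for $\theta$ is extremal for both $\theta_\fa$ and $\theta_\fb$. It is therefore extremal for $\theta$ in $\supp(L\otimes L')$. Write the least of these points as $d+d'+k$. Lemma \ref{lem:singular}, applied to both embeddings, gives $d'+k\in\supp L'$ and $d+k\in\supp L$. Both points are extremal, and the claim follows.
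\end{proof}

\begin{lemma}\label{lem:aniso}
If neither $m$ nor $m'$ has an isotropic summand, then $k=0$.
\end{lemma}
\begin{proof}
The vector $\beta k$ is a difference of two classes $[K_U]$, and also of two classes $[K'_{U'}]$, with $U$ and $U'$ extremal. By \eqref{eq:spans}, it lies in $\Span\fa\cap\Span\fb$. Choose lattice points $a\in\fa$ and $b\in\fb$ such that $a+\beta k\in\fa$ and $b+\beta k\in\fb$.

The multiset of summands of $a+b+\beta k$ is the union of those of $a+\beta k$ and $b$. It is also the union of those of $a$ and $b+\beta k$. Cancel the summands common to $a+\beta k$ and $a$. We obtain
$$\beta k=z_1-z_2,$$
where $z_1$ and $z_2$ have no common summand, and all their summands lie in $\fa\cap\fb$.

Let $z$ be a lattice point of $\fa\cap\fb$. It is orthogonal to $g$, to $g'$ and to every lattice point of $\fa\cap\fb$. We also have $\theta\in C(z)$, so that $z_\theta^+=z$.

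Write $F=L(m'')$ and $g''=g(m'')$. Every $\ell$-weight $A^c$ of $F\otimes F^*$ is an $\ell$-weight of $L\otimes L^*\otimes L'\otimes L'^*$. Since $z\in C(g)\cap C(g')$, it satisfies $z\cdot c\leq0$. By Theorem \ref{thm:newton}(2) and Corollary \ref{cor:dual}, this means that $z\in C(g'')$. Hence $z\perp g''$.

The map $g\mapsto g_\theta^+$ is additive on orthogonal classes. By Proposition \ref{prop:face},
$$(g''+z_1)_\theta^+=g_\theta^++g'^+_\theta-\beta k+z_1=(g+g'+z_2)_\theta^+ .$$
Theorem \ref{thm:inj} gives $g''+z_1=g+g'+z_2$. So every summand $z$ of $z_1$ is a summand of $g$ or of $g'$. As $z\perp z$ and $z$ is not isotropic, it is rigid.

Let $M$ be the general cokernel of such a class $z$. Then $w_\theta M$ is a quotient of $M$, so $\Hom(K,w_\theta M[1])=0$ by rigidity. Moreover $\chi(K,w_\theta M)=0$ by the choice of $\theta$. Hence $\Hom(M,w_\theta M)=0$, that is, $w_\theta M=0$.

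It follows that the general cokernel $M''$ of class $g''$ satisfies $\ddim w_\theta M''\geq\ddim w+\ddim w'$. On the other hand, $d+d'+k+\ddim w_\theta M''$ is an extremal point of $\supp(L\otimes L')$, so it is at most $d+d'+\ddim w+\ddim w'$. Thus $k=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2) and (3)]
Let $F$ be a simple submodule of $L\otimes L'$. We have $k=0$, by Proposition \ref{prop:indep} in case (2) and by Lemma \ref{lem:aniso} in case (3). So $F$ contains the space $(L\otimes L')_{d+d'}$, which has dimension one by Lemma \ref{lem:extremal}.

Since $g\perp g'$, we have $\Delta(g+g')=\Delta(g)+\Delta(g')$, and $d+d'$ is a vertex of this polytope. By Theorem \ref{thm:newton}(2), it lies in the support of the composition factor $L(mm')$. The socle of $L\otimes L'$ is therefore $L(mm')$.

The hypotheses are symmetric, and they are invariant under $m\mapsto m^*$, which is induced by an automorphism of $\Lambda$. So the same argument applies to the dual of $L\otimes L'$, and shows that the head of $L\otimes L'$ is also $L(mm')$. As this factor has multiplicity one, $L\otimes L'$ is simple. The converse in (3) is a case of (1).
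\end{proof}

A non-trivial simple module is \emph{prime} if it is not a tensor product of two non-trivial modules. We obtain the counterpart of the factorization of generic variables proved in \cite{Dupont}.

\begin{corol}\label{cor:prime}
Let $m=m_1\cdots m_s$ be a canonical decomposition. Then each $L(m_i)$ is prime. If no $m_i$ is isotropic, then
$$L(m)\simeq L(m_1)\otimes\cdots\otimes L(m_s),$$
and this is the only factorization of $L(m)$ into prime modules, up to order.
\end{corol}
\begin{proof}
By Theorem \ref{thm:main}(1), the highest monomials of the factors in any tensor factorization of a simple module are pairwise orthogonal. Their canonical decompositions therefore partition that of their product. In particular each $L(m_i)$ is prime. The factorization follows from Theorem \ref{thm:main}(3) by induction on $s$. Applied to the parts of the partition, it also shows that each prime factor of $L(m)$ has exactly one summand.
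\end{proof}

\section{The dual canonical basis}

Let $\Pi$ be the preprojective algebra of $Q$. The irreducible components of the varieties of $\Pi$-modules are the closures of the conormal bundles to the orbits of representations of $Q$. For such a component $Z$, let $b_Z\in\mathbf B^*$ be dual to the intersection complex of the corresponding orbit. We work at $q=1$. By positivity of the structure constants, this does not affect the question of whether a product lies in the basis up to a power of $q$.

\begin{theorem}\label{thm:GS}
Let $Z$ and $Z'$ be two irreducible components.
\begin{enumerate}
\item If $b_Zb_{Z'}\in\mathbf B^*$, then $\Ext^1_\Pi(x,x')=0$ for general $(x,x')\in Z\times Z'$.
\item If $\Ext^1_\Pi$ vanishes on a product of dense open subsets of $Z$ and $Z'$, then $b_Zb_{Z'}\in\mathbf B^*$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Happel's theorem, the category of finitely generated projective $\Lambda$-modules is equivalent to $D^b(\C Q)$, in such a way that $\tau$ becomes the Auslander--Reiten translation. A representation $X$ of $Q$ thus defines a monomial $m$, and
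$$\Xi_m=\Hom(X,\tau X)=D\Ext^1(X,X)$$
is the fibre at $X$ of the conormal bundle to its orbit. For the $\Pi$-modules $x=(X,\xi)$ and $x'=(X',\xi')$, we have
$$\dim\Ext^1_\Pi(x,x')=\dim E(\xi,\xi')+\dim E(\xi',\xi),$$
see \cite[\S9]{AL}. By \cite{HL15}, the classes of these modules $L(m)$ span a subring of the Grothendieck ring of $\U$, and $[L(m)]\mapsto b_Z$ is an isomorphism from this subring onto the ring spanned by $\mathbf B^*$. The conventions of \cite{HL15} may differ from ours by a reflection and a shift of the parameter $r$, which preserve simplicity of tensor products. The result now follows from Theorem \ref{thm:main}.
\end{proof}

In type $\mathbb A$, the vectors $b_Z$ correspond to irreducible representations $\pi(Z)$ of general linear groups over a non-archimedean local field, and the product corresponds to parabolic induction \cite{LNT,LM}. Theorem \ref{thm:GS} therefore holds with the condition $b_Zb_{Z'}\in\mathbf B^*$ replaced by the irreducibility of $\pi(Z)\times\pi(Z')$. Theorem \ref{thm:main}(3) and Corollary \ref{cor:prime} carry over in the same way.

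\section{Conjecture: isotropic summands}\label{sec:conj}

Theorem \ref{thm:main} decides whether $L(m)\otimes L(m')$ is simple in all cases but one. In the remaining case $m\perp m'$, one of the two monomials has an isotropic summand, and orthogonality fails somewhere on every product of dense open sets. Leclerc's example is of this kind \cite{GS,LM}, and there the product is not simple. So the hypothesis in Theorem \ref{thm:main}(3) cannot be dropped. In line with \cite{GS,LM}, we expect the same behaviour in general, but we have not proved it.

\begin{conj}
The condition in Theorem \ref{thm:main}(2) is also necessary for $L(m)\otimes L(m')$ to be simple.
\end{conj}

\end{document}
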